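\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\G{\mathbf G}\def\M{\mathbf M}\def\bH{\mathbf H}\def\bT{\mathbf T}\def\bZ{\mathbf Z}
\def\tr{\operatorname{tr}}\def\Hom{\operatorname{Hom}}\def\vol{\operatorname{vol}}
\def\la{\lambda}\def\s{\sigma}\def\ep{\epsilon}\def\vp{\varphi}

\begin{document}
\title[Tempered representations, $R$--groups, and cusp forms]{Tempered representations, $R$--groups, and a Honda--Tate theorem for cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group over a finite extension $F\neq\Q_p$ of $\Q_p$. Let $\s$ be a discrete series representation of a Levi subgroup whose central character is given by Weil numbers, subject to an integrality condition on their slopes. We prove that every constituent of the representation induced from $\s$ is a local component of a cohomological cuspidal automorphic representation. For simply connected groups, including $Spin_m$ and the exceptional groups, this covers the whole elliptic tempered spectrum and every Knapp--Stein $R$--group. The proof constructs automorphic induction from twisted Levi subgroups with exact control of one local component.
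\end{abstract}
\maketitle

\section*{Introduction}
Let $F$ be a finite extension of $\Q_p$ and $G$ a split connected reductive group. An irreducible tempered representation of $G(F)$ is a constituent of an induced representation $i_P(\s)$, with $P=MN$ parabolic and $\s$ in the discrete series of $M(F)$. The Knapp--Stein $R$--group of $\s$ governs the constituents and determines which are elliptic \cite{Ar3}. Ban and Goldberg \cite{BG} computed these groups for $GSpin_m$, with a view towards $Spin_m$ and towards the part $R$--groups play in the theory of automorphic forms. Here we address a question underlying that use of $R$--groups: which of the representations so classified actually occur in cusp forms?

For discrete series the answer is due to Clozel \cite{Cl}: all of them occur, up to twist. For the rest of the tempered spectrum, the general theorems known to us are approximations. Local components of cusp forms are dense in the tempered dual, and are equidistributed for the Plancherel measure in suitable families (see \cite{Sh2,FLM} and \cite[\S3.8]{BP}). Such results cannot detect an individual constituent of $i_P(\s)$ when $P\ne G$, since it has Plancherel measure zero. The entire locus where the $R$--group is nontrivial has measure zero. For symplectic and orthogonal groups one can turn to Arthur's classification \cite{Ar4}, but there is no such tool for general $G$.

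Only countably many representations of a semisimple group can occur, so an exact statement needs an arithmetic hypothesis. Ours is that the central character of $\s$ is given by Weil numbers, with an integrality condition on their slopes. Our main result is that, if $F\neq\Q_p$, \emph{every irreducible constituent of $i_P(\s)$ is then a local component of a cuspidal automorphic representation which is in the discrete series, of regular weight, at infinity} (cf.\ Theorem \ref{main}). There is no restriction on $p$, and $\s$ need not be generic or supercuspidal. When $G$ is simply connected the hypothesis holds for every $\s$ with central character of finite order. Thus every elliptic tempered representation is automorphic, and every $R$--group is realized at a point where all constituents are automorphic (cf.\ Corollary \ref{elliptic}). For $GSpin_m$ the statement on central characters of finite order holds after a fixed unramified twist (cf.\ Corollary \ref{gspin}). The number field is constructed in the course of the proof, and we prove no converse. The exclusion of $\Q_p$ should be necessary already for $SL_2$ (cf.\ Remark \ref{Qp}).

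As in Honda's theorem on abelian varieties \cite{Ho}, the global objects come from complex multiplication. We place $\s$ in a cusp form $\xi$ on an outer form of $M$ split by a CM extension, and transfer $\xi$ to a form of $G$. This automorphic induction, with control of the component at one place, is our second result. It holds for every $F$ (cf.\ Theorem \ref{induction}).

The outer form of $M$ is rarely endoscopic for $G$, but it is joined to $G$ by a chain of endoscopic groups. The difficulty is that the spectra of the intermediate groups are unknown, and endoscopic transfer has signs, so unknown forms might cancel the constituent we want. We first twist $\xi$ by a large power $\psi^n$ of a Hecke character. The exponent at $p$ that we are following is then $p$--adically larger than every exponent which carries a sign, and there is no cancellation. The twist changes the local component and makes the induced representation irreducible. We then let $n$ tend to $0$ in the $\ell$--adic topology, for an auxiliary prime $\ell$ at which the forms are ordinary. In the limit all constituents of $i_P(\s)$ appear together.

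Several ingredients are borrowed. The test functions which compute Jacquet modules, and their transfer, come from Casselman \cite{Cas} and Shin \cite{Sh1}. Kret and Shin \cite{KrS} use large translates of them to isolate a leading term in the stable trace formula, measuring size in the archimedean sense. Our $p$--adic bound on exponents is of the type proved by V.~Lafforgue \cite{Laf}. The limit argument uses Hida's ordinary parts \cite{Hi} and congruences in the trace formula (compare \cite{Ma}), and the idea of interpolating a transfer goes back to Chenevier \cite{Ch}. We use only the strongly regular elliptic part of the stabilization. No case of the weighted fundamental lemma, and no Langlands correspondence for $M(F)$ or $G(F)$, is assumed.

Section 1 fixes the global groups and Hecke characters. Section 2 proves the estimates and congruences for Hecke operators and globalizes discrete series. Section 3 treats a single endoscopic step. Automorphic induction is established in Section 4 and applied to the tempered spectrum in Section 5.

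\section{Preliminaries}
Let $G$ be a pinned split reductive group, with Borel pair $(B,T)$, character lattice $X=X^*(T)$, coroot lattice $Q^\vee$, Weyl group $W$, and half sum of positive roots $\rho=\rho_G$. Let $P=MN$ be a standard parabolic subgroup and $A$ the connected center of $M$. Put $\rho_N=\rho_G-\rho_M$, so that $2\rho_N\in X^*(M)$. The functors $i_P$ and $r_P$ of induction and Jacquet restriction are normalized. Discrete series representations are unitary, and $\omega_\s$ is the central character of $\s$. For $a\in X_*(T)$, let $P_a$ be the parabolic subgroup with roots $\{\alpha\mid\langle\alpha,a\rangle\ge0\}$.

Suppose $P=P_a$, and $\nu\in X^*(M)$ is positive on the coroots of $N$. Then
\begin{equation}\label{strict}
\langle x\nu,a\rangle<\langle\nu,a\rangle\qquad(x\in W,\ x\notin W_M).
\end{equation}
Indeed, $\nu-x\nu$ is a nonnegative combination of simple roots. If it is orthogonal to $a$, it lies in the span of the roots of $M$. It is then orthogonal to $\nu$ for a $W$--invariant inner product, which forces $x\nu=\nu$.

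\subsection{Global groups}
Let $K\ne\Q$ be totally real, with adele ring $\A$, and let $E/K$ be a CM extension unramified at all finite places. Fix a CM type $\Xi$, which also indexes the real places of $K$. The words \emph{split} and \emph{inert} refer to finite places of $K$ and to $E/K$. Above each split $w$ fix a place $\tilde w$ of $E$.

Let $\G$ be the quasi-split $K$--form of $G$ obtained by twisting along $E/K$ by the pinned automorphism which acts on $X$ as $-w_0$, with $w_0$ the longest element of $W$. We use boldface in this way for every split group. Thus $\M$ is defined by the longest element of $W_M$, and is not a Levi subgroup of $\G$. The group $\G$ has anisotropic center and a reductive model over $\mathcal O_K$, and each $\G(K_\tau)$, $\tau\in\Xi$, has a compact Cartan subgroup. At a split place, $\tilde w$ identifies $\G(K_w)$ with $G(K_w)$. Each element of $X^*(G)$ defines a homomorphism $\G\to U(1)$.

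By the Hasse principle \cite[Ch.~6]{PR}, $H^1(K,\G_{sc})=\prod_\tau H^1(K_\tau,\G_{sc})$. Each $y$ in this finite set gives an inner twist $\G_y$, with $\G_y(\A_f)=\G(\A_f)$.

A \emph{weight} for $G$ is a tuple $\la=(\la_\tau)_{\tau\in\Xi}$ of elements of $\rho+X$. It defines an infinitesimal character, and we write $V(\la_\tau)$ for the algebraic representation of $G$ with infinitesimal character $\la_\tau$. Call $\la$ \emph{very regular} if $|\langle\la_\tau,\alpha^\vee\rangle|\ge2$ for all $\tau$ and all roots $\alpha$. An irreducible unitary representation with such an infinitesimal character is in the discrete series \cite{SR,VZ}. For very regular $\la$, let $\mathcal A(G,\la)$ be the set of discrete automorphic representations of the groups $\G_y$ which have infinitesimal character $\la$ and are unramified at all inert places. They are cuspidal by \cite{Wa}.

\subsection{Hecke characters}
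A unitary Hecke character $\Omega$ of $E$ has \emph{type} $(k_\tau)$, with $k_\tau\in\frac12\Z$, if $\Omega_\tau(z)=(z/|z|)^{2k_\tau}$ for $\tau\in\Xi$. We put $k_{\bar\tau}=-k_\tau$ and write $\Omega_w$ for $\Omega_{\tilde w}$. The absolute value on $\overline\Q_q$ has $|q|=q^{-1}$.

\begin{lemma}\label{hecke}
Let $w$ be a split place above the prime $q$. Then $\Omega_w(q)$ is algebraic, is a unit outside $q$, and has all its complex conjugates of modulus one. For an isomorphism $\iota:\C\to\overline\Q_q$,
$$|\iota\Omega_w(q)|=q^{\sum k_\tau},$$
the sum being over the embeddings $\tau:E\to\C$ for which $\iota\tau$ induces $\tilde w$.
\end{lemma}
\begin{proof}
Choose $h\ge1$ and $z\in E^\times$ such that $z$ is a unit outside $\tilde w$ and $z/q^h$ is a unit at $\tilde w$. Since $\Omega(z)=1$, the number $\Omega_w(q)^{2h}\prod_{\tau\in\Xi}(\tau z/\bar\tau z)^{2k_\tau}$ is a root of unity. All the assertions follow.
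\end{proof}

\begin{lemma}\label{chars}
\begin{enumerate}[(a)]
\item There is a Hecke character $\mu$ of $E$, of type $k_\tau=\frac12$ and unramified at inert places, whose restriction to $\A^\times$ is the quadratic character $\eta$ of $E/K$.
\item Let $m_E$ be the number of roots of unity in $E$. For $\tau\in\Xi$ there is an automorphic character $\theta_\tau$ of $U(1)$, unramified at all finite places, which is $z\mapsto z^{m_E}$ at $\tau$ and trivial at the other real places.
\item Let $v$ be split and let $\chi$ be an unramified character of $K_v^\times$ of finite order. Then $\chi$ is the component at $v$ of an automorphic character of $U(1)$ which is trivial at real and inert places.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case we prescribe the character on an open subgroup. It extends provided it is trivial on the rational points of that subgroup.

For (a), use $\A^\times E_\infty^\times J$, where $J$ consists of the finite unit ideles congruent to $1$ above one split place prime to $m_E$. If $z\in E^\times$ lies in this group, then $z/\bar z$ is a root of unity congruent to $1$. Thus $z\in K^\times$, where $\eta$ is trivial. For (b), the integral points of $U(1)$ are the roots of unity of $E$.

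For (c), let $k$ be the order of $\chi$, and let $\Gamma$ be the finitely generated group of points of $U(1)(K)$ integral outside $v$. An element of $E^\times$ which is a $2k$--th power at a set of primes of density one is a $k$--th power \cite[Ch.~IX, \S1]{NSW}. So for each class in $\Gamma/\Gamma^{2k}$ on which $\chi\neq1$, there is a split $w\ne v$ where it is not a $2k$--th power. Use the subgroup $(\mathcal O_w^\times)^{2k}$ at these places, $K_v^\times$ at $v$, and the maximal compact subgroup elsewhere.
\end{proof}

We fix $\mu$ and the $\theta_\tau$. For an automorphic representation $\xi$ of $\M(\A)$ and a split place $w$, put
$$\xi_w^G=\xi_w\otimes(\mu_w\circ2\rho_N).$$
If the infinitesimal character of $\xi$ is the weight $(\la_\tau-\rho_N)$ for $M$, we call $\la$ the \emph{$G$--weight} of $\xi$. For $a\in X_*(A)$, consideration of $z\mapsto\omega_\xi(a(z/\bar z))\mu(z)^{\langle2\rho_N,a\rangle}$ shows that
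\begin{equation}\label{central}
\text{the }\omega_{\xi_w^G}\circ a\text{ are components of a Hecke character of type }(\langle\la_\tau,a\rangle).
\end{equation}

\subsection{Central extensions}
Let $1\to Z\to\tilde G\to G\to1$ be a central extension of split groups, with $Z$ a torus. Then $\bZ$ is a power of $U(1)$. The map $\tilde\G\to\G$ is surjective on $K_w$--points at split places, and on integral points at all finite places.

\begin{lemma}\label{zext}
\begin{enumerate}[(a)]
\item If $\tilde\Pi\in\mathcal A(\tilde G,\la)$ is trivial on $\bZ(K_w)$ for almost all split $w$, then some $\Pi\in\mathcal A(G,\la)$ has the same components at all split places.
\item If $\Pi$ is cuspidal on the quasi-split group $\G$ and unramified at inert places, there is such a representation of $\tilde\G(\A)$ whose infinitesimal character and components at split places are pulled back from $\Pi$.
\end{enumerate}
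\end{lemma}
\begin{proof}
(a) The primes of $E$ split over $K$ have density one, so $\tilde\Pi$ is trivial on $\bZ(\A)$. By the Hasse norm theorem, $\bZ(\A)\tilde\G_y(K)\backslash\tilde\G_y(\A)$ is an open and closed subset of $\G_y(K)\backslash\G_y(\A)$. Extend the forms in $\tilde\Pi$ by zero. They are square integrable automorphic forms, and we take for $\Pi$ a constituent of the discrete spectrum to which they project nontrivially.

(b) Let $I$ be the image of $\tilde\G(\A)$. We claim that $\G(\A)=\G(K)\,I\,\G(K_\infty)$. Since $\G$ is quasi-split, $\G(\A)=\bT_0(\A)I$, with $\bT_0$ a maximal torus of a Borel subgroup over $K$. At a place $u$ we have
$$\operatorname{coker}\bigl(\tilde\bT_0(K_u)\to\bT_0(K_u)\bigr)=\ker\bigl(H^1(K_u,\bZ)\to H^1(K_u,\tilde\bT_0)\bigr).$$
This is trivial if $u$ is split. By Tate--Nakayama duality it is one and the same subgroup of $X_*(Z)/2$ for all inert and real $u$. A family of such classes with sum zero comes from $H^1(K,\bZ)$, and then from $\bT_0(K)$ by the Hasse principle for $\tilde\bT_0$. We can make the sum zero by a change at one real place, which proves the claim.

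Now take a nonzero form in $\Pi$, spherical at the inert places. By the claim, a translate of it by $\G(K_\infty)$ has nonzero pullback to $\tilde\G(\A)$. Any irreducible summand of the cuspidal representation generated by this pullback has the required properties.
\end{proof}

\section{Hecke operators in regular weight}
Let $\la$ be very regular. Put $D_y(\la)=\bigoplus_{\pi_\infty}\Hom(\pi_\infty,L^2_{disc}(\G_y))$, where $\pi_\infty$ runs over the discrete series with infinitesimal character $\la$. This is an admissible representation of $\G(\A_f)$. Arthur's formula \cite[Theorem 6.1, Corollary 6.2]{Ar2} reads
\begin{equation}\label{lefschetz}
\tr(f\mid D_y(\la))=\sum_\gamma c(\gamma)\,O_\gamma(f)\prod_{\tau\in\Xi}\tr\bigl(\tau(\gamma)^{-1}\mid V(\la_\tau)\bigr).
\end{equation}
Here $\gamma$ runs over the semisimple classes of $\G_y(K)$ which are elliptic at infinity, and $O_\gamma$ is the orbital integral. For fixed $f$ only finitely many $\gamma$ contribute, independently of $\la$. Proper Levi subgroups give no terms: since $K\neq\Q$, their restrictions of scalars have no real maximal torus which is compact modulo the $\Q$--split center.

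The nonzero constant $c(\gamma)$ is independent of $\la$. Up to a sign and the order of a component group, it is the Euler--Poincar\'e volume of the connected centralizer of $\gamma$. Let $J\subset\prod_u\G(\mathcal O_u)$ be neat and open, and let $f=[JgJ]$ be the characteristic function of $JgJ$ divided by $\vol(J)$. By Harder's theorem \cite{Har}, $c(\gamma)O_\gamma(f)$ is then, up to a factor from a finite set of rational numbers, a sum of Euler characteristics of manifolds. Hence
\begin{equation}\label{integral}
c(\gamma)\,O_\gamma([JgJ])\in d_0^{-1}\Z,
\end{equation}
with $d_0$ independent of $g$ and $\gamma$.

We also recall the following fact from Casselman's theory. Let $w$ be split, above $q$, and let $J_w$ be a principal congruence subgroup. For $a\in X_*(T)$ we have $[J_wa(q)J_w]^m=[J_wa(q)^mJ_w]$. The nonzero eigenvalues of $[J_wa(q)J_w]$ on $\pi^{J_w}$ are $\delta_{P_a}(a(q))^{-1/2}$ times the eigenvalues of $a(q)$ on the corresponding fixed vectors of $r_{P_a}(\pi)$. The same holds for the Iwahori subgroup when $a$ is dominant.

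\begin{lemma}\label{slope}
Let $w$ be split, above $q$. Let $\tau_1\in\Xi$ and $\iota:\C\to\overline\Q_q$ be such that $\iota\tau_1$ induces $\tilde w$. If $\Pi\in\mathcal A(G,\la)$, every eigenvalue $z$ of $a(q)$ on $r_{P_a}(\Pi_w)$ satisfies
$$|\iota z|\le C\max_{x\in W}q^{\langle x\la_{\tau_1},a\rangle},$$
where $C$ is independent of $\Pi$ and $\la_{\tau_1}$.
\end{lemma}
\begin{proof}
Apply \eqref{lefschetz} to $[Ja(q)^mJ]$. In the norm given by a $G(\mathcal O_w)$--stable lattice, the inverse of an element of $J_wa(q)^mJ_w$ acts on $V(\la_{\tau_1})$ with norm at most $\max q^{m\langle\nu',a\rangle}$, where $\nu'$ runs over the weights. The factors for $\tau\ne\tau_1$ are bounded by the $m$--th power of a constant independent of $J$ and $\la_{\tau_1}$. By \eqref{integral} the trace is $O(R^m)$, with $R$ of the asserted form. The rational function $\sum_m\tr([Ja(q)J]^m)t^m$ therefore has no pole in $|t|<R^{-1}$. So all eigenvalues of $[Ja(q)J]$ have absolute value at most $R$, for every $J$.
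\end{proof}

\subsection{Ordinary parts}
Let $P=P_a$ and $\nu$ be as in \eqref{strict}. Suppose $\la_{\tau_1}$ is dominant. For $n\ge0$, let $\la(n)$ be obtained from $\la$ by adding $n\nu$ to $\la_{\tau_1}$. Let $\ell$ be a prime which splits completely in $E$, let $l$ be a place of $K$ above $\ell$, and identify $\C$ with $\overline\Q_\ell$ so that $\tau_1$ induces $\tilde l$. Let $J=\prod J_u$ be neat, with $J_l$ the standard Iwahori subgroup. Put
$$U_n=\ell^{\langle\la(n)_{\tau_1}-\rho,\,a\rangle}\,[J_l\,a(\ell)\,J_l].$$
Let $X_n\subset\bigoplus_yD_y(\la(n))^J$ be the sum of the generalized eigenspaces of $U_n$ whose eigenvalues are $\ell$--adic units.

\begin{proposition}\label{ordinary}
The dimension of $X_n$ is bounded independently of $n$. If $f$ is a Hecke operator of level $J$ away from $\ell$, then $\tr(f\mid X_{j!})\to\tr(f\mid X_0)$ in $\overline\Q_\ell$ as $j\to\infty$.
\end{proposition}
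\begin{proof}
Write $V_n=V(\la(n)_{\tau_1})$, and choose a lattice $L_n\subset V_n^\vee$ stable under the group scheme $G$ over $\Z_\ell$. The operator $u=\ell^{\langle\la(n)_{\tau_1}-\rho,a\rangle}a(\ell)$ preserves $L_n$. Modulo $\ell^m$, its $m$--th power is the projection onto the summand $L'_n$ dual to $V_n^N$. Note that $V_n^N=V_0^N\otimes\nu^n$.

The first assertion follows by Hida's argument \cite{Hi}. The space $D_y(\la(n))^J$ embeds in the cuspidal cohomology of the locally symmetric space of level $J$, and hence in its cohomology. Use $L_n$ as the coefficient lattice at $\tau_1$, and fixed lattices at the other $\tau$. The kernel of $L_n/\ell\to L_n'/\ell$ is stable under $J_l$ and is killed by $u$. Thus $U_n$, acting on cohomology modulo $\ell$, factors through the cohomology of a local system whose rank is independent of $n$. The space has the homotopy type of a finite complex, so the bound follows.

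For the second assertion we may take $f=[JgJ]$. Let $t_n(m)$ be the trace of $fU_n^m$ on $\bigoplus_yD_y(\la(n))^J$, for $m\geq1$. A class $\gamma$ contributing to \eqref{lefschetz} is conjugate at $l$ to $j_1a(\ell)^m$ for some $j_1\in J_l$. Write $j_1=n_1m_1\bar n_1$ in the Iwahori factorization for $P$. The normalized factor of $\gamma$ at $\tau_1$ is
$$\tr(j_1u^m\mid L_n)\equiv\nu(m_1)^{-n}\tr(m_1^{-1}\mid V_0^N)\pmod{\ell^m},$$
and $\nu(m_1)\in\Z_\ell^\times$. The other factors are integral and independent of $n$. By \eqref{integral}, $d_0t_n(m)$ is integral, and
$$d_0t_n(m)\equiv d_0t_0(m)\pmod{\ell^{\min(m,k)}}\qquad\text{if }(\ell-1)\ell^k\mid n.$$
Taking $f=1$ shows that the eigenvalues of $U_n$ are integral. So $U_n^{i!}$ tends to the projector onto $X_n$. Put $m=i!$ and let $i\to\infty$.
\end{proof}

\subsection{Discrete series}
We need the following form of Clozel's theorem \cite{Cl}. We include the argument because we must control the ramification.

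\begin{proposition}\label{seed}
Let $v$ be split, let $\s$ be a discrete series representation of $M(K_v)$, and let $\la$ be a weight for $M$. For all large $j$ there is a cuspidal representation $\xi$ of $\M(\A)$ with infinitesimal character $(\la_\tau+2j\rho_M)$ such that $\xi_v$ is an unramified twist of $\s$. It may be taken unramified outside $v$ and one other split place, where it is a subquotient of a principal series.
\end{proposition}
\begin{proof}
Let $M^1\subset M(K_v)$ be the common kernel of the unramified characters. The central elements of $\M(K)$ which lie in $M^1$ and are integral outside $v$ form a finite group. Choose a split $w\ne v$ prime to its order. Let $J^v$ be the pro-unipotent radical of the Iwahori subgroup at $w$, and hyperspecial elsewhere.

For $f\in C_c^\infty(M^1)$, let $m_j(f)$ be the trace of $f\otimes[J^v]$ in \eqref{lefschetz} for $\M$, divided by $\prod_\tau\dim V(\la_\tau+2j\rho_M)$. The only central term is $\gamma=1$. At a noncentral elliptic element, the ratio of character to dimension tends to zero \cite[\S1]{CC}. Hence $m_j(f)\to cf(1)$, with $c>0$.

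By \cite{BDK} there is $f\in C_c^\infty(M^1)$ whose trace is $1$ on the unitary unramified twists of $\s$ and $0$ on all other irreducible tempered representations. Its trace vanishes outside the unramified twists of finitely many irreducible representations. Moreover $f(1)>0$ by the Plancherel formula. So it suffices to show that the twists of a fixed nontempered unitary $\pi'$ have mass tending to zero for $m_j$.

The restriction of $\pi'$ to $M^1$ is not weakly contained in $L^2(M^1)$. Thus some self-adjoint $h\in C_c^\infty(M^1)$ has $\|\pi'(h)\|=1$ and has norm $r<1$ on $L^2(M^1)$. The mass in question is at most $m_j(h^{*2k})$, whose limit is at most $c\|h\|_2^2r^{2k-2}$. Let $k\to\infty$.
\end{proof}

\section{Endoscopic transfer and Jacquet modules}
In this section $G_{der}$ is simply connected and $M\ne G$. Choose a simple root outside $M$, and a fundamental weight $\varpi\in X$ for it. Put $s=\varpi(-1)\in\hat T$. Let $H$ be the split group with maximal torus $T$ and dual group $Z_{\hat G}(s)^\circ$. Its roots are the $\alpha$ with $\langle\varpi,\alpha^\vee\rangle$ even, and we give them the order induced from $G$. Then $H$ has fewer roots than $G$, and has a standard parabolic subgroup $P_H=MN_H$. Let
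$$W_s=\{x\in W\mid x(s)\in sZ(\hat G)\}.$$
This group contains $W_H$ and preserves the roots of $H$.

\begin{lemma}\label{datum}
There is $b\in X^*(H)$ with $b\equiv2\rho_G-2\rho_H\pmod{2X}$. The pair $(\bH,s)$ is part of an elliptic endoscopic datum for $\G$, with an embedding ${}^L\bH\to{}^L\G$ given on $W_E$ by $\beta=b\circ\mu:W_E\to Z(\hat H)$.
\end{lemma}
\begin{proof}
Fix $c\in W_K\setminus W_E$. Let $n_G$ and $n_H$ be the Tits representatives of the longest Weyl elements. The element $n_Gc\in{}^L\G$ inverts $\hat T$ and has square $(2\rho_G)(-1)c^2$, and similarly for $H$. Two automorphisms of $\hat H$ which invert $\hat T$ differ by conjugation by an element of $\hat T$. So for some $t\in\hat T$, the element $tn_Gc$ acts on $\hat H$ as $n_Hc$ does. It centralizes $s$, and has the same square as $n_Gc$. Together with $\hat H\times W_E$ it generates an endoscopic datum, which is elliptic since $\bH$ has anisotropic center.

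Because $G_{der}$ is simply connected, this datum admits an $L$--embedding over a real place \cite[Proposition 1]{La}. By the formulas for the squares, its restriction $\C^\times\to Z(\hat H)$ takes $-1$ to $(2\rho_G-2\rho_H)(-1)$. This element of order at most two therefore lies in $Z(\hat H)^\circ$, which gives $b$. As a character of $W_E$, $\mu$ is inverted by $c$ and has $\mu(c^2)=-1$. It follows that the assignments $hw\mapsto h\beta(w)w$ on $\hat H\times W_E$ and $n_Hc\mapsto tn_Gc$ define the embedding.
\end{proof}

The embedding shifts infinitesimal characters by $b/2$. At a split place it twists by the character $\beta_w=\mu_w\circ b$ of $H(K_w)$. We use the existence of smooth transfer, and the fundamental lemma for spherical Hecke algebras \cite{Ng,Wal,Hal}. Transfer factors are normalized by a global Whittaker datum. They are extended to the $\G_y$ as for pure inner twists, so that the product formula holds \cite[\S4.4]{Ka2}.

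\subsection{Isolating $H$}
Let $\la$ be very regular. Let $\vp_\tau$ be the discrete parameter for $\G(K_\tau)$ whose restriction to $\C^\times$ is $z\mapsto(z/\bar z)^{\la_\tau}$. Its centralizer is $\hat T[2]$. The characters of this group index the packet of $\vp_\tau$ over all pure inner forms, and the trivial character gives the generic member.

An element of $Q^\vee/2Q^\vee$ gives such a character. It also gives a class in $H^1(K_\tau,\G_{sc})$, since $Q^\vee/2Q^\vee$ is the first cohomology of a compact Cartan subgroup of $\G_{sc}$. Thus each $\ep\in\mathcal E_G=(Q^\vee/2Q^\vee)^\Xi$ determines a twist $\G_y$ and a discrete series representation $\pi(\ep,\la)$ of $\G_y(K_\infty)$. Put
$$D^G(\ep,\la)=\Hom(\pi(\ep,\la),L^2_{disc}(\G_y)),\qquad\ep(s)=\prod_\tau\ep_\tau(s).$$
Let $\Lambda$ be the set of weights $\la'$ for $H$, taken modulo $W_H$ at each $\tau$, such that $\la'_\tau+b/2\in W_s\la_\tau$ for all $\tau$. They are very regular for $H$.

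\begin{proposition}\label{identity}
Let $v$ be split, and let $S$ be a sufficiently large finite set of split places not containing $v$. Suppose $f=\bigotimes f_u\in C_c^\infty(\G(\A_f))$ is the unit at inert places and spherical outside $S\cup\{v\}$. For $w\in S$, suppose $f_w$ and its transfer $f_w^H$ are supported on conjugates of strongly $G$--regular elements of $T(K_w)$. Then, with a constant $c>0$,
\begin{equation}\label{spectral}
\sum_{\ep\in\mathcal E_G}\ep(s)\tr\bigl(f\mid D^G(\ep,\la)\bigr)=c\sum_{\la'\in\Lambda}\ \sum_{\ep'\in\mathcal E_H}\tr\bigl(f^H\mid D^H(\ep',\la')\bigr).
\end{equation}
\end{proposition}
\begin{proof}
Let $g_\ep$ be a pseudo-coefficient of $\pi(\ep,\la)$. It is cuspidal at two or more places, so the simple trace formula \cite[Theorem 7.1]{Ar1} applies to $f\otimes g_\ep$. As $\la$ is very regular, only discrete series are seen at infinity, and these do not occur in representations unitarily induced from proper Levi subgroups. So the spectral side is $\tr(f\mid D^G(\ep,\la))$. The geometric side consists of strongly regular elliptic terms. Its stabilization \cite[\S6.4]{KS} is
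$$\sum_{\bH'}\iota(\G,\bH')\,ST^{\bH'}\bigl(f^{\bH'}\otimes g_\ep^{\bH'}\bigr).$$
Here $(\bH',s')$ runs over elliptic endoscopic data, with $z$--pairs where necessary. The constants $\iota(\G,\bH')$ are positive and independent of $y$, and $ST$ is the stable sum over strongly regular elliptic classes.

We use Shelstad's character identities in the Whittaker normalization (\cite{She}, \cite[\S5.6]{Ka1}). The stable character of a tempered parameter $\vp'=(\vp'_\tau)$ vanishes on $g_\ep^{\bH'}$ unless each $\vp'_\tau$ maps to a conjugate of $\vp_\tau$. In that case its value is $\prod_\tau\ep_\tau(s'_\tau)$, where $s'_\tau$ is the image of $s'$ in $\hat T[2]Z(\hat G)$. The Kottwitz signs are trivial, because the twists come from $\G_{sc}$. Summing against $\ep(s)$, we find that the left side of \eqref{spectral} is
\begin{equation}\label{inverted}
|\mathcal E_G|\sum_{\bH'}\iota(\G,\bH')\sum_{\vp'}ST^{\bH'}\bigl(f^{\bH'}\otimes g_{\vp'}\bigr).
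\end{equation}
The inner sum is over those $\vp'$ with $s'_\tau\in sZ(\hat G)$ for all $\tau$. The function $g_{\vp'}$ has stable character $1$ at $\vp'$ and $0$ at the other tempered parameters.

Suppose $\bH'$ contributes to \eqref{inverted}. It is unramified outside $S\cup\{v\}$ \cite[Proposition 7.5]{Ko}. It is split at every $w\in S$, since it shares a split maximal torus with $G$ there. So its splitting field over $E$, which has degree at most $|W|$, is unramified outside $v$ and totally split above $S$. There are only finitely many extensions of this degree unramified outside $v$. By Chebotarev's theorem, if $S$ is large then $\bH'$ splits over $E$. Such a datum is determined by its localization at a real place, where it is equivalent to $(\bH,s)$.

Thus only $\bH$ contributes, and its parameters $\vp'$ are those with infinitesimal character in $\Lambda$. Finally, the derivation of \eqref{inverted} applies equally to $(H,1,\la',f^H)$ in place of $(G,s,\la,f)$. In that case only the principal datum survives, and
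$$\sum_{\ep'}\tr\bigl(f^H\mid D^H(\ep',\la')\bigr)=|\mathcal E_H|\,ST^{\bH}\bigl(f^H\otimes g_{\vp'}\bigr).\qedhere$$
\end{proof}

\subsection{Contracting test functions}
Let $w$ be split, above $q$, and let $Q=P_a$ be a standard parabolic subgroup with Levi factor $L$. We shall take $Q=P$ or $Q=B$. An element of $L(K_w)$ is \emph{contracting} if its eigenvalues on the Lie algebra of the unipotent radical of $Q$ have absolute value less than one. For $h\in C_c^\infty(L(K_w))$, the translate $h^{(m)}(g)=h(a(q)^{-m}g)$ is supported on contracting elements when $m$ is large.

If $h$ is supported on contracting elements, there is a function $h^{\uparrow G}$, supported on the conjugates of the support of $h$, with the same normalized orbital integrals as $h$ at regular contracting elements. Casselman's theorem \cite{Cas} gives
\begin{equation}\label{ascent}
\tr\pi(h^{\uparrow G})=\tr r_Q(\pi)(h)
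\end{equation}
for admissible $\pi$; see \cite[\S3]{Sh1} and \cite[\S3]{KrS}.

For $x\in W_H\backslash W/W_L$, let $Q_x$ be the parabolic subgroup of $H$ defined by $xa$. Its Levi factor $L_x$ is an endoscopic group of $L$. The following is the descent formula of \cite[\S6]{Sh1} in our situation.

\begin{lemma}\label{descent}
A transfer of $h^{\uparrow G}$ to $H$ is $\sum_x(h_x)^{\uparrow H}$, where $h_x$ is a transfer of $h$ to $L_x$, and the ascent is along $Q_x$. Moreover:
\begin{enumerate}[(a)]
\item There are constants $c_x\ne0$ such that $c_x^m(h_x)^{(m)}$ is a transfer of $h^{(m)}$.
\item If $x\in W_s$, or if $L=T$, then $x$ identifies $L$ with $L_x$. We may then take $h_x=c_w\,\beta_w\cdot(h\circ x^{-1})$, with $c_w\ne0$ independent of $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose a strongly $G$--regular $\gamma_H$ matches a contracting element of $L(K_w)$. Two contracting elements which are conjugate in $G$ are conjugate in $L$. So $a$ defines a canonical rational cocharacter of the centralizer of $\gamma_H$. It is conjugate in $H$ to $xa$ for a unique double coset $x$. Thus $\gamma_H$ is conjugate to a $Q_x$--contracting element of $L_x$, unique up to conjugacy in $L_x$.

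With the discriminant term omitted, the transfer factor for $(G,H)$ restricts to a transfer factor for $(L,L_x)$. Comparing normalized orbital integrals gives the first assertion. Part (a) is the equivariance of transfer factors under the center of $L$ \cite[\S4.4]{LS}. In (b) the endoscopic element is central in $\hat L$, so the restricted factor is a constant multiple of $\beta_w$. The constant can be read off on $T(K_w)$, where the factor for $(G,H)$ is the single function $c_w\beta_w$.
\end{proof}

\section{Automorphic induction}
Now $G$ is any split group. Fix a split place $v$, above $p$. Throughout this section, $\xi$ is a cuspidal automorphic representation of $\M(\A)$ such that:
\begin{enumerate}[(i)]
\item $\xi$ has a $G$--weight $\la$ which is very regular;
\item $\xi$ is unramified at the inert places;
\item $\xi_w$ is a subquotient of a principal series for every split $w\ne v$.
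\end{enumerate}
Choose $\tau_1\in\Xi$, a cocharacter $a$ with $P=P_a$, and $\nu_0\in X^*(M)$ positive on the coroots of $N$. Put $\psi=\theta_{\tau_1}\circ\nu_0$ and $\nu=m_E\nu_0$. The twist $\xi(n)=\xi\otimes\psi^n$ has $G$--weight $\la(n)$, obtained by adding $n\nu$ at $\tau_1$. It is very regular for large $n$.

Let $z_n$ be the scalar by which $a(p)$ acts on $\xi(n)_v^G$. Choose $\iota_p:\C\to\overline\Q_p$ so that $\iota_p\tau_1$ induces $\tilde v$. By Lemma \ref{hecke},
\begin{equation}\label{size}
|\iota_pz_n|=|\iota_pz_0|\,p^{n\langle\nu,a\rangle}.
\end{equation}

\begin{proposition}\label{large}
Let $S$ be a sufficiently large finite set of split places not containing $v$. For $w\in S$, let $\chi_w$ be a character occurring in $r_{B\cap M}(\xi_w^G)$. Then for all large $n$ there is $\Pi\in\mathcal A(G,\la(n))$ such that:
\begin{enumerate}[(1)]
\item $\xi(n)_v^G$ is a subquotient of $r_P(\Pi_v)$;
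\item $\chi_w\psi_w^n$ is a subquotient of $r_B(\Pi_w)$ for $w\in S$;
\item $\Pi_w$ is the spherical subquotient of $i_P(\xi(n)_w^G)$ for split $w\notin S\cup\{v\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on the number of roots of $G$ outside $M$. If there are none, take $\Pi=\xi(n)$.

We may assume $G_{der}$ is simply connected. Indeed, choose a central extension $\tilde G$ of $G$ by a split torus $Z$ which has this property. Pull $\xi$ back by Lemma \ref{zext}(b), applied to $M$. A representation satisfying (3) for $\tilde G$ is trivial on $Z(K_w)$ for almost all split $w$, since $2\rho_N$ and $\nu_0$ are trivial on $Z$. It descends by Lemma \ref{zext}(a).

Take $H$ and $b$ as in Section 3. Then $e=\rho_N-\rho_{N_H}-b/2$ lies in $X^*(M)$. Let $\mu_1$ be the automorphic character of $U(1)$ with $\mu_1(z/\bar z)=\mu(z)^2$, and put $\xi'=\xi\otimes(\mu_1\circ e)$. The $H$--weight of $\xi'$ is $\la-b/2$, and
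$$(\xi')^H_w\otimes\beta_w=\xi_w^G$$
at all split places. By induction, for large $n$ there is $\Pi_H\in\mathcal A(H,\la(n)-b/2)$ satisfying (1)--(3) for $\xi'$ and the characters $\chi_w\beta_w^{-1}$. Every discrete series representation of every twist $\bH_y$, with the given infinitesimal character, arises from some $\ep'$. So the finite part of $\Pi_H$ occurs on the right side of \eqref{spectral} for $\la(n)$.

Let $\mathcal H$ be the tensor product of $C_c^\infty(M(K_v))$, the $C_c^\infty(T(K_w))$ for $w\in S$, and the spherical Hecke algebras of $G$ at the other split places. Given $h=\bigotimes h_w\in\mathcal H$, apply \eqref{spectral} with $f_w=(h_w^{(m_w)})^{\uparrow G}$ for $w\in S\cup\{v\}$, and $f_w=h_w$ at the other split places. Here all $m_w$ are large, and we use $P$ at $v$ and $B$ on $S$. By \eqref{ascent} and Lemma \ref{descent}, both sides are finite linear combinations of exponential functions of $(m_w)$. We may therefore equate the coefficients of $z_n^{m_v}$, and then set the other $m_w$ equal to zero.

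Consider the term on the right indexed at $v$ by $x\in W_H\backslash W/W_M$. As a function of $m_v$, it is a combination of powers of numbers $c_xz$. Here $z$ is an eigenvalue of $(xa)(p)$ on the Jacquet module along $Q_x$ of a member of $\mathcal A(H,\la')$, with $\la'_{\tau_1}\in W_s(\la_{\tau_1}+n\nu)-b/2$. The other components of $\la'$ lie in a finite set independent of $n$. Lemma \ref{slope} gives
$$|\iota_p(c_xz)|\le C\max_{x'\in W_s}p^{n\langle x'\nu,\,xa\rangle},$$
with $C$ independent of $n$ and $h$. If $x\notin W_sW_M$, then \eqref{strict} and \eqref{size} show that $c_xz\ne z_n$ for large $n$. These terms drop out.

Lemma \ref{descent}(b) applies to all the remaining terms, at $v$ and on $S$. Hence the right side becomes a nonzero constant times the character of an admissible $\mathcal H$--module, with no signs. This module is a direct sum of generalized eigenspaces in Jacquet modules of the $D^H(\ep',\la')$, twisted by $\beta$ and transported by Weyl elements. The contribution of $\Pi_H$, with all Weyl elements trivial, has as a subquotient the irreducible $\mathcal H$--module described by (1)--(3).

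By linear independence of characters, that module occurs on the left side. So it occurs in the Jacquet module of some $D^G(\ep,\la(n))$, among the vectors spherical at inert places. This gives $\Pi$.
\end{proof}

\begin{lemma}\label{generic}
For large $n$, condition (1) implies $\Pi_v\simeq i_P(\xi(n)_v^G)$.
\end{lemma}
\begin{proof}
Put $\delta=\xi_v^G$. Decomposing $r_P(\Pi_v)$ by cuspidal support, we find a quotient $\delta'\psi_v^n$, where $\delta'$ is one of the finitely many irreducible representations with the same cuspidal support as $\delta$. So $\Pi_v$ embeds in $i_P(\delta'\psi_v^n)$.

The geometric lemma filters $r_Pi_P(\delta'\psi_v^n)$ by pieces indexed by $W_M\backslash W/W_M$. The piece for the identity is $\delta'\psi_v^n$. On any other piece the eigenvalues of $a(p)$ have $\iota_p$--absolute value $O(p^{n\langle x\nu,a\rangle})$ for some $x\notin W_M$. They differ from $z_n$ for large $n$. Hence $\delta'\simeq\delta$, and $\delta\psi_v^n$ occurs just once in $r_Pi_P(\delta\psi_v^n)$. By Frobenius reciprocity $i_P(\delta\psi_v^n)$ has only scalar endomorphisms. It is unitary, so it is irreducible.
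\end{proof}

We can now remove the twist.

\begin{theorem}\label{induction}
Let $\xi$ satisfy (i)--(iii), and suppose $\la_{\tau_1}$ is dominant for some $\tau_1\in\Xi$. Let $\pi$ be any irreducible constituent of $i_P(\xi_v^G)$. Then there is $\Pi\in\mathcal A(G,\la)$ such that $\Pi_v\simeq\pi$, and such that $\Pi_w$ is the spherical subquotient of $i_P(\xi_w^G)$ for almost all split $w$.
\end{theorem}
\begin{proof}
Choose a prime $\ell\ne p$ which splits completely in $E$, with $\xi$ and $\mu$ unramified above $\ell$. Choose $l$ and $\C\simeq\overline\Q_\ell$ as for Proposition \ref{ordinary}. Take $S$ as in Proposition \ref{large}, containing the places above $\ell$, and let $\Pi(n)$ be the resulting representations.

Let $J$ be hyperspecial outside $S\cup\{v\}$ and Iwahori at $l$. At any other $w\in S$, let $J_w$ be a principal congruence subgroup with $\chi_w$ trivial on $J_w\cap T(K_w)$. Take $J_v$ so small that $J$ is neat and $\pi^{J_v}\ne0$. Since $\psi$ is unramified, (2) and Jacquet's lemma show that $\Pi(n)_w^{J_w}\ne0$ for $w\in S$.

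By (2) at $l$, one eigenvalue of $U_n$ on $\Pi(n)_l^{J_l}$ is
$$\ell^{\langle\la(n)_{\tau_1},a\rangle}\ \omega_{\xi(n)_l^G}(a(\ell)).$$
This is an $\ell$--adic unit, by \eqref{central} and Lemma \ref{hecke}.

Let $\mathcal H'$ be the tensor product of the Hecke algebra of $(G(K_v),J_v)$ and the spherical Hecke algebras at the split places outside $S\cup\{v\}$. For $n\ge0$, let $Y_n$ be the $\mathcal H'$--module $i_P(\xi(n)_v^G)^{J_v}$, with the spherical algebras acting as in (3). By Lemma \ref{generic} and the preceding paragraph, $Y_n$ is a submodule of $X_n$ for large $n$.

For $f\in\mathcal H'$, the formula for induced characters writes $\tr(f\mid Y_n)$ as a fixed finite linear combination of $n$--th powers. The numbers raised to these powers are products of values of $\psi_w$ at places $w\nmid\ell$, so they are $\ell$--adic units by Lemma \ref{hecke}. Thus $\tr(f\mid Y_{j!})\to\tr(f\mid Y_0)$. With Proposition \ref{ordinary} this gives
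$$\tr(f\mid X_0)-\tr(f\mid Y_0)=\lim_{j\to\infty}\tr(f\mid X_{j!}/Y_{j!}).$$
Along a subsequence the modules on the right have constant dimension. Their limit is a pseudocharacter of that dimension, and so is the trace of an $\mathcal H'$--module over $\overline\Q_\ell$ \cite{Ta,Ro}. Therefore every irreducible constituent of $Y_0$ occurs in $X_0$. Apply this to $\pi^{J_v}$.
\end{proof}

\section{Tempered and elliptic representations}
Let $F/\Q_p$ have degree $d$, and let $\s$ be a discrete series representation of $M(F)$. We say $\s$ is \emph{of Weil type} if the numbers $z_a=\omega_\s(a(p))$, for $a\in X_*(A)$, satisfy the following conditions.
\begin{enumerate}[(W1)]
\item Each $z_a$ is algebraic, is a unit outside $p$, and has all its complex conjugates of modulus one.
\item For each isomorphism $\iota:\C\to\overline\Q_p$ there is $\kappa\in d\rho+X$ with $|\iota z_a|=p^{\langle\kappa,a\rangle}$ for all $a$.
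\end{enumerate}
If $d\rho\in X$, these hold whenever $\omega_\s$ has finite order. This is the case if $G$ is semisimple and simply connected, or if $d$ is even.

Call an irreducible representation $\pi$ of $G(F)$ \emph{regularly automorphic} if there are $E/K$ as in Section 1, a split place $v$ with $K_v\simeq F$, a very regular weight $\la$, and $\Pi\in\mathcal A(G,\la)$ with $\Pi_v\simeq\pi$. Thus $\Pi$ is a cuspidal representation of a form of $G$ over a totally real field, the form is split at $v$, and $\Pi_\infty$ is in the discrete series.

\begin{theorem}\label{main}
Let $G$ be a split connected reductive group over $F\ne\Q_p$. Let $\s$ be a discrete series representation of $M(F)$ of Weil type. Then every irreducible constituent of $i_P(\s)$ is regularly automorphic. The field, the place and the weight can be taken to be the same for all the constituents.
\end{theorem}
\begin{proof}
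We first construct the fields. Choose distinct primes $q_1,q_2\equiv-1\pmod{8p}$. The CM field $k=\Q(\sqrt{-q_1},\sqrt{-q_2})$ is unramified at all finite places over its real subfield, and $p$ splits completely in it. By (W1) there is a Galois CM field $E_1\subset\C$ containing $k$ and all the $z_a$. Let $E_0$ be the decomposition field of a prime $\mathfrak P$ of $E_1$ above $p$. It contains $k$, so it is a CM field, unramified at all finite places over its real subfield $K_0$. The place $\tilde v_0$ of $E_0$ below $\mathfrak P$ has completion $\Q_p$, and lies over a split place $v_0$ of $K_0$.

By weak approximation and Krasner's lemma there is a totally real extension $K/K_0$ of degree $d$ with $K\otimes K_{0,v_0}\simeq F$. Put $E=KE_0$. Let $v$ and $\tilde v$ be the unique places above $v_0$ and $\tilde v_0$. Let $\Xi$ be induced from a CM type $\Xi_0$ of $E_0$.

For each $\iota:\C\to\overline\Q_p$ there is exactly one embedding $\tau_0$ of $E_0$ such that $\iota\tau_0$ induces $\tilde v_0$, and every $\tau_0$ arises in this way. The embeddings $\tau$ of $E$ for which $\iota\tau$ induces $\tilde v$ are the $d$ extensions of $\tau_0$. If $\tau_0$ is the restriction of $g\in\operatorname{Gal}(E_1/\Q)$, then $\iota$ induces $g\mathfrak P$ on $E_1$. So the element $\kappa$ in (W2) can be chosen to depend only on $\tau_0$. Choose $\la_\tau\in\rho+X$ so that
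\begin{equation}\label{sums}
\sum_{\tau\mid\tau_0}\langle\la_\tau,a\rangle=\langle\kappa(\tau_0),a\rangle\qquad(\tau_0\in\Xi_0,\ a\in X_*(A)).
\end{equation}

Apply Proposition \ref{seed} to $\s\otimes(\mu_v\circ2\rho_N)^{-1}$ and the weight $(\la_\tau-\rho_N)$. This replaces $\la_\tau$ by $\la_\tau+2j\rho_M$, which is dominant and very regular for $M$, and it preserves \eqref{sums}. Next twist the resulting $\xi$ by $\prod_\tau(\theta_\tau\circ\nu_0)^{n_\tau}$, with $\nu_0$ as in Section 4. Since $d\ge2$, we can choose integers $n_\tau$ which sum to zero over each $\tau_0$, are all large in absolute value, and are positive at some $\tau_1$. Then \eqref{sums} still holds, $\la$ is very regular for $G$, and $\la_{\tau_1}$ is dominant. Also $\xi$ satisfies (i)--(iii), and $\xi_v^G\simeq\s\otimes\chi$ with $\chi$ unramified.

Compare $z_a$ with $\omega_{\xi_v^G}(a(p))$, using \eqref{central} and Lemma \ref{hecke}. Both are algebraic, are units outside $p$, and have modulus one at all archimedean places. By \eqref{sums} they have the same absolute value under every $\iota$ with $\tau_0\in\Xi_0$. Complex conjugation inverts both, which gives the same conclusion for the other $\iota$. So their ratio $\chi(a(p))$ is a root of unity for every $a$, and $\chi$ has finite order.

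Write $\chi=\prod_i\chi_i\circ e_i$, with $e_i\in X^*(M)$ and $\chi_i$ unramified of finite order. By Lemma \ref{chars}(c), a further twist makes $\xi_v^G\simeq\s$ without affecting $\la$ or (i)--(iii). Now apply Theorem \ref{induction}.
\end{proof}

\begin{corollary}\label{elliptic}
Let $G$ be split, semisimple and simply connected over $F\ne\Q_p$.
\begin{enumerate}[(a)]
\item If $\s$ is in the discrete series of $M(F)$ and $\omega_\s$ has finite order, every constituent of $i_P(\s)$ is regularly automorphic.
\item Every irreducible elliptic tempered representation of $G(F)$ is regularly automorphic.
\item For every $\s$ in the discrete series of $M(F)$ there are unramified twists $\s'$, arbitrarily close to $\s$, such that $R(\s')=R(\s)$ and every constituent of $i_P(\s')$ is regularly automorphic.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) is the theorem, since $\rho\in X$. If $i_P(\s)$ has an elliptic constituent, some $r\in R(\s)$ has no nonzero fixed vector in $X_*(A)$ \cite[\S2]{Ar3}. Then $t\mapsto t\,r(t)^{-1}$ is an isogeny of $A$, and $\omega_\s$ is trivial on the image of $A(F)$. So $\omega_\s$ has finite order, and (b) follows from (a).

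For (c), the unitary unramified twists of $\s$ form a compact torus. Take as origin a twist with central character of finite order. The torsion points are then exactly the twists with this property. The stabilizer $W(\s)$ acts by affine maps preserving the torsion points, so they are dense in its fixed locus. If $\s'$ is such a point close to $\s$, then $W(\s')=W(\s)$. For each reflection $w_\alpha\in W(\s)$, we obtain $\s'$ from $\s$ by twisting by a character of the Levi subgroup $M_\alpha$ attached to $\alpha$. So the rank one Plancherel measures of $\s$ and $\s'$ vanish for the same roots, and $R(\s')=R(\s)$.
\end{proof}

\begin{corollary}\label{gspin}
Let $F\ne\Q_p$, and let $G$ be split with $G_{der}$ simply connected, for instance $G=GSpin_m$. There is a unitary unramified character $\zeta$ of $G(F)$ with the following property. If $\s$ is in the discrete series of a Levi subgroup and $\omega_\s$ has finite order, then $\pi\otimes\zeta$ is regularly automorphic for every constituent $\pi$ of $i_P(\s)$.
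\end{corollary}
\begin{proof}
Since $X$ maps onto the weight lattice, there is $e\in X^*(G)$ with $e/2\in\rho+X$. In an imaginary quadratic field where $p$ splits, let $t$ generate the $h$--th power of a prime above $p$. Choose an unramified character $\zeta_0$ of $F^\times$ with $\zeta_0(p)^{2h}=(t/\bar t)^d$, and put $\zeta=\zeta_0\circ e$. Then $\s\otimes\zeta$ is of Weil type, with $\kappa=\pm de/2$.
\end{proof}

\begin{remark}\label{Qp}\normalfont
For $G=SL_2$ and $\s$ the trivial character of $T(F)$, Corollary \ref{elliptic}(a) amounts to the existence of a Hilbert eigenform whose Hecke polynomial at $v$ has a double root. (To our recollection, Hilbert eigenforms with such double roots were exhibited by Chida.) For elliptic modular forms, Coleman and Edixhoven \cite{CE} exclude double roots in weight two, and in higher weight if crystalline Frobenius is semisimple. The same obstruction is expected whenever $K_v=\Q_p$. We therefore expect Theorem \ref{main} to be false for $F=\Q_p$, although we do not prove this.
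\end{remark}

\end{document}
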